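\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{open}[theorem]{Open Problem}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sR}{\mathsf R}
\newcommand{\bU}{\bar U}
\newcommand{\bV}{\bar V}
\newcommand{\bM}{\bar M}
\newcommand{\tU}{\tilde U}
\newcommand{\tV}{\tilde V}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

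\title{Exact Range Asymptotics and the Scaling Limit of\\ Balanced Excited Random Walk in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the range $R_n$ of the two-dimensional balanced excited random walk satisfies $R_n(\log n)^2/n\to\kappa$ in every $L^p$, $p<\infty$. The constant $\kappa\approx 8.03$ is determined by the self-similar solution of a nonlinear renormalisation flow. After its vertical coordinate is stretched by $\log n/\sqrt\kappa$, the walk converges to planar Brownian motion. In particular, the range exponent sought by Angel, Holmes and Ram\'irez exists and equals~$1$.
\end{abstract}

\section{Introduction and main results}

The balanced excited random walk (BERW) $Z_n=(X_n,Y_n)$ starts at the origin of $\Z^2$ and moves as follows. When it leaves a site for the first time it goes up or down, and whenever it leaves that site again it goes left or right. The sign of each step is decided by a fair coin. Write $R_n=\#\{Z_0,\dots,Z_n\}$.

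The model is due to Benjamini, Kozma and Schapira \cite{BKS}, who conjectured that on the diffusive scale its trace collapses onto a horizontal line. Angel, Holmes and Ram\'irez \cite{AHR} proved this. They showed that $\E R_n=O(n/\sqrt{\log\log n})$, and also that $R_n\ge n^{4/7}/\log^2n$ with high probability. To our knowledge these are the best published bounds. More is known about related walks. The two three-dimensional versions are transient, by Peres, Schapira and Sousi \cite{PSS} and Peres and Qin \cite{PQ}. Qin \cite{Qin} studied the planar walk whose later departures use all four directions. He proved that it is recurrent and that its range is asymptotic to $\pi n/\log n$, as for simple random walk \cite{DE}. That walk makes simple random walk steps at all but a vanishing fraction of times. For the BERW, the rare first departures are the only source of vertical motion.

We determine the range of the BERW to leading order. Let $y$ be the solution of
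\begin{equation}\label{ode}
 y''(s)=-\frac{2s\,y'(s)^{5/2}}{s\,y'(s)+y(s)},\qquad y(0)=0,\quad y'(0)=1.
\end{equation}
By Lemma \ref{L:ode}, $y$ increases to a finite limit $y(\infty)$. Set
\[ \kappa=\big(4\pi/y(\infty)\big)^2. \]
Numerically $y(\infty)\approx4.435$ and $\kappa\approx8.03$. These approximations play no role in the proofs.

\begin{theorem}\label{T:range}
For the BERW and every $p\in[1,\infty)$,
\[ \frac{(\log n)^2}{n}\,R_n\longrightarrow\kappa\qquad\text{in }L^p. \]
\end{theorem}

The range is the clock of the vertical coordinate, so the theorem identifies a nondegenerate scaling limit.

\begin{corollary}\label{C:BM}
For every $T>0$, the process
\[ \Big(\frac{X_{\lfloor nt\rfloor}}{\sqrt n},\ \frac{\log n}{\sqrt{\kappa n}}\,Y_{\lfloor nt\rfloor}\Big)_{t\in[0,T]} \]
converges weakly to standard planar Brownian motion. Its trace converges in law to the Brownian trace, in the Hausdorff metric.
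\end{corollary}

Theorem \ref{T:range} settles the four open problems on the range posed in the introduction of \cite{AHR}. The exponent $\alpha=\lim\log R_n/\log n$ exists and equals $1$. The proposed improvement of the exponent $4/7$ therefore holds, and the proposed upper bound with an exponent below $1$ is false. The estimate $\alpha\approx0.78$ reported there is compatible with the logarithmic correction: at $n=10^8$ we have $\kappa n/\log^2n\approx n^{0.80}$.

The constant $\kappa$ is also the value of a control problem. Call a nearest neighbour walk from the origin \textbf{admissible} if, with respect to some filtration, the axis of each step is determined by the past, its sign is a fair coin independent of the past, and at most one vertical step is made from each site. Let $H_j$ and $N_j$ count the horizontal and vertical steps among the first $j$. The BERW is admissible, with $N_j=R_{j-1}$, and it is asymptotically optimal in the following sense.

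\begin{theorem}\label{T:opt}
For every $\eta>0$ we have $\P\big(N_n>(\kappa+\eta)n/\log^2n\big)\to0$, uniformly over admissible walks.
\end{theorem}

Here is the heuristic behind the proofs. Put $S\approx\frac12\log n$ and contract the horizontal axis by $S$. In a square of side $e^{tS}$, let $S^2U$ and $V$ be the average numbers of horizontal and vertical departures per site. These fields satisfy $\partial_1^2U+\partial_2^2V=\text{noise}$. Suppose that at level $t$ they are related by $V=F_t(U)$. Linearising around the slope $a=F_t'(U)$, one finds that between levels $t$ and $t+h$ the noise gives $U$ a variance $h\sigma_a^2(U,V)$, where
\begin{equation}\label{sigma}
 \sigma_a^2(U,V)=\frac{U+V/a}{\pi\sqrt a}.
\end{equation}
Averaging $F_t$ over these fluctuations leads to the flow
\begin{equation}\label{flow}
 \partial_tF=\cL F,\qquad \cL F(U):=\tfrac12\,\sigma^2_{F'(U)}\big(U,F(U)\big)\,F''(U).
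\end{equation}
The rule of the BERW is the initial condition $F_0(U)=\one_{\{U>0\}}$. The corresponding self-similar solution is described by \eqref{ode}, and $\kappa=4F_1'(0)$. We make this rigorous by comparing the walk with strict subsolutions and supersolutions of \eqref{flow}.

Flows in the logarithm of the scale occur in other critical problems. The closest to ours is the one found by Dunlap and Gu \cite{DGu} and Dunlap and Graham \cite{DGr} for the nonlinear stochastic heat equation; see also \cite{ABK}. We also borrow three ideas from analysis. They are the invariant density of a non-divergence form operator \cite{PV,Law}, the sign $\int\varphi_{11}\varphi_{22}\ge0$ from compensated compactness \cite{Tar}, and the construction of bounded solutions of an underdetermined equation by duality \cite{BB}. Occupation identities and Fourier bounds on quadratic forms are used for related walks in \cite{PQ,Qin}.

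We do not address the recurrence conjecture of \cite{BKS}. Our argument gives no rate of convergence, and so leaves the following question.

\begin{open}
Does Theorem \ref{T:range} hold almost surely? What is the order of the fluctuations of $R_n$?
\end{open}

\subsection*{Organisation}
Section \ref{S:dens} defines the occupation densities and states four propositions about them. Section \ref{S:main} deduces the main results. Section \ref{S:noise} estimates the noise. Sections \ref{S:upper} and \ref{S:lower} prove the upper and lower bounds for one step of the flow. Section \ref{S:sat} treats the initial condition and the regions of high density.

We use the Burkholder--Davis--Gundy (BDG) inequalities, including their Hilbert space version, and the Calder\'on--Zygmund, Whitney and maximal theorems from \cite{Stein}.

\section{Occupation densities}\label{S:dens}

Throughout, $n\to\infty$. For each $n$ we are given an admissible walk, which may depend on $n$, an integer $S$, and a stopping time $\tau$ such that
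\begin{equation}\label{standing}
 S\asymp\log n,\qquad H_\tau+S^2N_\tau\asymp n,
\end{equation}
with deterministic implied constants.

Put $\zeta_j=(X_j/S,Y_j)$, so that $\zeta_{j+1}=\zeta_j+\xi_jd_je_{i(j)}$. Here $\xi_j=\pm1$ is the sign of the step, $i(j)\in\{1,2\}$ is its axis, and $d_j\in\{1/S,1\}$ is its length. On the segment $\zeta_j+[-d_j,d_j]e_{i(j)}$, let $\iota_j$ be the uniform probability measure and $\tilde\iota_j$ the probability measure with symmetric triangular density. Define
\[ \sU=\frac1S\sum_{j<\tau,\ i(j)=1}d_j^2\,\tilde\iota_j,\qquad \sV=\frac1S\sum_{j<\tau,\ i(j)=2}d_j^2\,\tilde\iota_j. \]
These measures have masses $H_\tau/S^3$ and $N_\tau/S$, whose sum is of order $\fm:=n/S^3$.

Subscripts on test functions denote derivatives. Taylor's formula gives, exactly,
\[ \varphi(\zeta_{j+1})-\varphi(\zeta_j)=\xi_jd_j\int\varphi_{i}\,d\iota_j+\tfrac12d_j^2\int\varphi_{ii}\,d\tilde\iota_j,\qquad i=i(j). \]
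Summing over $j$, we get for every smooth $\varphi$
\begin{equation}\label{ito}
 \int\varphi_{11}\,d\sU+\int\varphi_{22}\,d\sV=\frac2S\Big(\varphi(\zeta_\tau)-\varphi(0)-\sum_{j<\tau}\xi_jd_j\int\varphi_{i(j)}\,d\iota_j\Big).
\end{equation}

Let $Q=[-\frac12,\frac12)^2$, and set
\[ U_r(x)=r^{-2}\sU(x+rQ),\qquad V_r(x)=r^{-2}\sV(x+rQ),\qquad M_r=U_r+V_r. \]
If $r$ is an integer, one vertical step from every site would give $V_r\equiv1$. Hence $V_r\le1$. For a random function $g$ on $\R^2$ write
\[ \bE[g]=\fm^{-1}\,\E\int_{\R^2}g(x)\,dx, \]
so that $\bE M_r\asymp1$.

A \textbf{scale} is a sequence $r=r_n\ge1$ of powers of two with $r^2=O(S\fm)$. A property of pairs $(U,V)$ \textbf{holds at scale $r$} if
\[ \bE\big[M_r\,\one\{(U_r,V_r)\text{ does not have the property}\}\big]\to0. \]

We will choose scales near which the densities hardly fluctuate. Consider the strictly convex function $\omega(s)=s^2/(1+|s|)$. By Jensen's inequality, $\mathcal J(r)=\bE[\omega(U_r)+\omega(V_r)]$ is nonincreasing along powers of two, and it is bounded. A scale $r\to\infty$ is \textbf{regular} if $\mathcal J(2^{-k}r)-\mathcal J(2^kr)\to0$ for every fixed $k$. By the pigeonhole principle, any window of consecutive scales whose number tends to infinity contains a regular scale.

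\begin{lemma}\label{L:reg}
Let $r$ be regular and $\eta,\Lambda>0$. Let $B$ be a rectangle tiled by translates of a smaller rectangle, all sides being fixed powers of two times $r$. Let $s(x)$ be the density of $\sU$ in $x+B$, and $s'(x)$ its density in a given tile. Then $\bE\one\{|s-s'|\ge\eta,\ s\wedge s'\le\Lambda\}\to0$. The same holds for $\sV$.
\end{lemma}

\begin{proof}
The average over tiles of $\bE[\omega(s')-\omega(s)-\omega'(s)(s'-s)]$ is the Jensen gap between the two rectangles. It is at most $\mathcal J(2^{-k}r)-\mathcal J(2^kr)$ for a fixed $k$. The integrand is nonnegative, and it is bounded away from zero on the set in question.
\end{proof}

A \textbf{profile} is a bounded function $F\in C^2[0,\infty)$ with $F(0)=0$ and $F'>0>F''$. A family of profiles is \textbf{compact} if it is uniformly bounded and compact in $C^2_{\rm loc}[0,\infty)$. The first proposition describes one step of the flow.

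\begin{prop}\label{P:step}
Let $\mathcal F$ be a compact family of profiles, $\Lambda\ge1$ and $\eta>0$. There is $h_0>0$, depending only on $\mathcal F,\Lambda,\eta$, with the following property. Let $F\in\mathcal F$, and let $r,r'$ be scales such that $r'$ is regular and $S^{-1}\log(r'/r)\to h\in(0,h_0]$.
\begin{enumerate}[label=\emph{(\roman*)},nosep]
\item If $V\le F(U)$ holds at scale $r$, then ``$U>\Lambda$ or $V\le F(U)+h\cL F(U)+\eta hU$'' holds at scale $r'$.
\item If $V\ge F(U)$ holds at scale $r$, then ``$U>\Lambda$ or $V\ge F(U)+h\cL F(U)-\eta hU$'' holds at scale $r'$.
\end{enumerate}
\end{prop}

The next two start the upper and lower iterations, and the last one handles large $U$.

\begin{prop}\label{P:crude}
If $r'$ is regular and $S^{-1}\log r'\to h>0$, then $V\le C_0U$ holds at scale $r'$ for some $C_0=C_0(h)$.
\end{prop}

\begin{prop}\label{P:init}
For the BERW, $\bE[U_1(1-V_1)]\to0$. Consequently $V\ge F(U)$ holds at scale $1$ for every profile with $\sup F<1$.
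\end{prop}

\begin{prop}\label{P:thick}
For every $\eta\in(0,1)$ there is $\Lambda$ such that, for the BERW, ``$U\le\Lambda$ or $V\ge1-\eta$'' holds at every regular scale $r$ with $S^{-1}\log r\to t\in(0,1]$.
\end{prop}

\section{Proof of the main results}\label{S:main}

\begin{lemma}\label{L:ode}
Equation \eqref{ode} has a unique solution in $C^2[0,\infty)$ with $y'>0$, and this solution is a profile.
\end{lemma}

\begin{proof}
In terms of $g=(y')^{-1/2}$ the equation is $g'=s/(s+g^2y)$, or equivalently
\[ g(s)=1+\int_0^s\Big(1+g(u)^2\int_0^1g(\theta u)^{-2}\,d\theta\Big)^{-1}du. \]
On continuous functions with $1\le g\le1+T$, the integrand is a Lipschitz function of $g|_{[0,u]}$ in the uniform norm. Picard iteration gives a unique solution on each interval $[0,T]$. We have $g'>0$, so $y''<0$ and $g^2y\ge s$. Therefore $(g^3)'\ge3s/(2y)$, and since $y$ increases, $g^3\ge3s^2/(4y)$. This gives $(y^{1/3})'\le Cs^{-4/3}$, so $y$ is bounded.
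\end{proof}

Put $f(s)=y\big(4\pi^2s/y(\infty)\big)/y(\infty)$. Then $f(\infty)=1$, $f'(0)=\kappa/4$, and $f''=-4\pi s(f')^{5/2}/(sf'+f)$. Substituting in \eqref{flow} shows that for $\lambda,\theta>0$,
\begin{equation}\label{selfsim}
 f_{\lambda,\theta}(U):=\lambda f(\lambda U/\theta^2)\qquad\text{satisfies}\qquad\partial_\theta f_{\lambda,\theta}=\cL f_{\lambda,\theta}.
\end{equation}
For fixed $\lambda$, for $\theta$ in a compact subset of $(0,\infty)$ and for $U\le\Lambda$, we have
\begin{equation}\label{strict}
 \cL f_{\lambda,\theta}(U)\le-cU,\qquad|\partial_\theta^2f_{\lambda,\theta}(U)|\le CU.
\end{equation}

\begin{proof}[Proof of Theorems \ref{T:range} and \ref{T:opt}]
Take $S=\lceil\frac12\log n\rceil$ and $\tau=\min\{j:H_j+S^2N_j\ge n\}$. For $t\in(0,1]$ choose a regular scale $r(t)\in[n^{t/2}S^{-5/4},n^{t/2}S^{-1}]$, and put $r(0)=1$. Then $S^{-1}\log r(t)\to t$, and $U_{r(1)}\le CS^{-1/2}$ everywhere. Fix a small $\eta>0$.

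\paragraph{Step 1. Upper bound.}
By Proposition \ref{P:crude}, $V\le1\wedge C_0U$ holds at scale $r(\eta)$. For $t\in[\eta,1]$ let
\[ F_t=f_{1+\eta,\ \theta_0+(1-\eta)(t-\eta)}, \]
where $\theta_0\in(0,\eta)$ is so small that $F_\eta(1/C_0)\ge1$. By concavity, $V\le F_\eta(U)$ holds at scale $r(\eta)$. Choose $\Lambda$ such that $F_t(\Lambda)\ge1$ for all these $t$. By \eqref{selfsim} and \eqref{strict}, for small $h$ and $U\le\Lambda$,
\[ F_{t+h}(U)\ge F_t(U)+h\cL F_t(U)+\tfrac12c\eta hU. \]
Take $h=(1-\eta)/k$ with $k$ large, and apply Proposition \ref{P:step}(i) $k$ times, using $V\le1$ when $U>\Lambda$. We find that $V\le F_1(U)\le F_1'(0)U$ holds at scale $r(1)$. As $\eta\to0$ we have $F_1'(0)\to\kappa/4$. Integrating over space therefore gives
\begin{equation}\label{up}
 \E\big(S^2N_\tau-\tfrac\kappa4H_\tau\big)_+=o(n)
\end{equation}
for every sequence of admissible walks.

\paragraph{Step 2. Lower bound.}
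Now consider the BERW, and let $F_t=f_{1-\eta,\ \eta+(1+\eta)t}$ for $t\in[0,1]$. These profiles are bounded by $1-\eta$. By Proposition \ref{P:init}, $V\ge F_0(U)$ holds at scale $1$. Take $\Lambda$ from Proposition \ref{P:thick}. For small $h$ and $U\le\Lambda$,
\[ F_{t+h}(U)\le F_t(U)+h\cL F_t(U)-\tfrac12c\eta hU. \]
Take $h=1/k$ with $k$ large, and apply Proposition \ref{P:step}(ii) $k$ times, using Proposition \ref{P:thick} when $U>\Lambda$. We find that $V\ge F_1(U)$ holds at scale $r(1)$. Since $U_{r(1)}\to0$ uniformly, $F_1(U_{r(1)})=(F_1'(0)+o(1))U_{r(1)}$. Integrating and letting $\eta\to0$ gives
\begin{equation}\label{low}
 \E\big(\tfrac\kappa4H_\tau-S^2N_\tau\big)_+=o(n).
\end{equation}

\paragraph{Step 3. Deterministic times.}
Note that $H_\tau+S^2N_\tau=n+o(n)$ and $\tau=H_\tau+o(n)$. Given $m$, take $n=\lfloor(1+\eta)(1+\kappa/4)m\rfloor$. By \eqref{up}, with probability tending to one, $\tau\ge m$ and $S^2N_\tau\le(1+2\eta)\kappa m/4$. Since $4S^2\sim\log^2m$ and the sequence of walks was arbitrary, Theorem \ref{T:opt} follows.

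The same argument with $1-\eta$ and \eqref{low} gives the matching lower bound for the BERW. Thus $N_m\log^2m/m\to\kappa$ in probability.

Finally, let $b=\lceil2\kappa m/\log^2m\rceil$. The continuation of the BERW after a stopping time is, after translation, admissible. By Theorem \ref{T:opt}, for large $m$ it makes $b$ vertical steps within time $m$ with conditional probability at most $1/2$. Hence $\P(N_m\ge jb)\le2^{-j}$ for all $j$, and the convergence holds in every $L^p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:BM}]
We may write $Z_j=(X'_{H_j},Y'_{N_j})$ with $X',Y'$ independent simple random walks. By Theorem \ref{T:range} and monotonicity, both $H_{\lfloor nt\rfloor}/n$ and $N_{\lfloor nt\rfloor}\log^2n/(\kappa n)$ converge to $t$ in probability, uniformly on $[0,T]$. Apply Donsker's theorem to $X'$ on the time scale $n$ and to $Y'$ on the time scale $\kappa n/\log^2n$.
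\end{proof}

\section{Estimates on the noise}\label{S:noise}

\subsection{Notation and preliminary lemmas}

Let $r\ge1$ be an integer, and suppose that $\eps=r/r'$ satisfies $S^{-1}\log(1/\eps)\to h>0$. Fix $x_0\in\R^2$. Translate and dilate the plane so that $x_0+r'Q$ becomes $Q$, and continue to write $\zeta_j$ for the positions of the walk. On $Q$ set
\[ U(x)=U_r(x_0+r'x),\qquad\bU=U_{r'}(x_0),\qquad\tU=U-\bU. \]
Define $V,\bV,\tV$ in the same way, and put $\bM=\bU+\bV$. The functions $U,V,\tU,\tV$ are extended by zero outside $Q$.

In these coordinates step $j$ has mass $\mu_j=d_j^2/(Sr'^2)$. Let $\nu_j$ be the image of $\iota_j$ convolved with the uniform density on $\eps Q$. Let $J_i$ be the set of $j<\tau$ with $i(j)=i$ and $\zeta_j\in(1+4\eps)Q$. Membership of $J_i$ is determined before $\xi_j$ is tossed, and $J=J_1\cup J_2$ contains every step that contributes to the fields in $Q$. Define
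\[ W_i=\sum_{j\in J_i}2\xi_j\sqrt{\mu_j/S}\;\nu_j,\qquad\varrho_i=\sum_{j\in J_i}\mu_j\nu_j,\qquad M^+=\sum_{j\in J}\mu_j. \]
We have $\varrho_2\le1$, for the same reason that $V_r\le1$.

Write $\Delta_a=\partial_1^2+a\partial_2^2$. Its fundamental solution is $G_a(x)=(4\pi\sqrt a)^{-1}\log(x_1^2+x_2^2/a)$. Put
\[ w_a^{(i)}=\partial_iG_a*W_i,\qquad w_a=w_a^{(1)}+w_a^{(2)}. \]
By \eqref{ito}, in the interior of $Q$ and for every $a>0$,
\begin{equation}\label{pde}
 \partial_1^2U+\partial_2^2V=\partial_1W_1+\partial_2W_2+\fs=\Delta_aw_a+\fs,\qquad\int|\fs|\le4/S.
\end{equation}
The term $\fs$ comes from the two endpoints of the path.

A \textbf{kernel} is a smooth function $K$ on $\R^2\setminus\{0\}$ that is homogeneous of degree $-1$. Let $[K]$ be its $L^2$ norm on the unit circle. Direct integration gives
\begin{equation}\label{knorm}
 [\partial_1G_a]^2=\frac1{4\pi a^{1/2}},\qquad[\partial_2G_a]^2=\frac1{4\pi a^{3/2}}.
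\end{equation}
Let $\sR$ be the Riesz transform, with multiplier $-ik_1/|k|$. Then $\partial_1G_a=\sR K_a$, where $K_a$ has Fourier transform $|k|/(k_1^2+ak_2^2)$. This $K_a$ is a kernel \cite[Proposition 2.4.8]{Gra}, and $[K_a]$ is locally bounded in $a$.

The operator $T_a=a\partial_2^2\Delta_a^{-1}$ is conjugate to $T_1$ by a dilation of one axis. It is therefore bounded on $L^p$ for $1<p<\infty$, and from $L^1$ to $L^{1,\infty}$, uniformly in $a$. It is a contraction on $L^2$.

\begin{lemma}\label{L:mom}
The following hold for large $n$, uniformly over kernels $K$.
\begin{enumerate}[label=\emph{(\alph*)},nosep]
\item If $|K^0(z)|\le|K(z)|\one_{\{|z|\le2\}}$ and $k_j=2\sqrt{\mu_j/S}\,K^0*\nu_j$, then $\sum_{j\in J_i}k_j^2\le9h[K]^2\,P*\varrho_i$ for some probability density $P$.
\item $\E\int_Q(K*W_i)^2\le C[K]^2\,\E M^+$ and $\E\int_{\R^2}(K*W_2)^6\le C[K]^6\,\E M^+$.
\end{enumerate}
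\end{lemma}

\begin{proof}
Split $K^0=K'+K''$, where $K'$ is the restriction to $|z|\le\eps$. By Jensen's inequality, $(K''*\nu_j)^2\le(K'')^2*\nu_j$. Since $\nu_j\le\eps^{-2}$, we also have $(K'*\nu_j)^2\le\eps^{-2}(\int|K'|)\,|K'|*\nu_j$. Now $\int(K'')^2\le[K]^2\log(2/\eps)$ and $(\int|K'|)^2\le2\pi\eps^2[K]^2$. This gives (a).

The first bound in (b) follows by orthogonality of martingale increments. For the second we use BDG at each point. By (a) and $\varrho_2\le1$, the part of $K$ in $|z|\le2$ contributes at most $C[K]^6\E M^+$. The remaining part has quadratic variation at most $4g(x)/S$, where $g=(K^2\one_{\{|z|>2\}})*\varrho_2$. As $\varrho_2\le1$ is supported in the unit disc,
\[ g(x)\le\frac{C[K]^2}{1+|x|}\qquad\text{and}\qquad\int\frac{g(x)\,dx}{(1+|x|)^2}\le C[K]^2M^+. \]
Hence $\int g^3\le C[K]^6M^+$.
\end{proof}

The walk may occupy a very small part of the square, so we normalise by its mass. Until the end of Section \ref{S:lower},
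\[ \av g=\bM^{-1}\int g\,dx, \]
and the norms $\|\cdot\|_p$ and $\|\cdot\|_{1,\infty}$ refer to the measure $dx/\bM$. Constants and periodic functions are integrated over $Q$. The next lemma holds equally for any multiple of Lebesgue measure.

\begin{lemma}\label{L:dual}
Let $\Xi_a=\sum_\beta\beta^{5/6}\|w^{(2)}_\beta\|_6$, where $\beta$ runs over $a,a/2,a/4,\dots$. For $g\in L^1\cap L^2$,
\[ a\,|\av{w_a^{(2)}g}|\le C(1+a)^{1/6}\,\Xi_a\,\|g\|_1^{2/3}\|\sR g\|_2^{1/3}. \]
\end{lemma}

\begin{proof}
We may assume that $\Xi_a<\infty$, so that $\beta w_\beta^{(2)}\to0$ in $L^6$. Comparing multipliers gives $w^{(2)}_{\beta/2}=(1+T_{\beta/2})w_\beta^{(2)}$. By telescoping,
\[ aw_a^{(2)}=\sum_\beta\tfrac\beta2(1-T_{\beta/2})w_\beta^{(2)}. \]
Let $g_\beta=(1-T_{\beta/2})g$. Then $\|g_\beta\|_{1,\infty}\le C\|g\|_1$. The multiplier $k_1^2/(k_1^2+\beta k_2^2/2)$ is at most $C((1+a)/\beta)^{1/2}|k_1|/|k|$, so $\|g_\beta\|_2\le C((1+a)/\beta)^{1/2}\|\sR g\|_2$. Conclude with H\"older's inequality and $\|g_\beta\|_{6/5}\le C\|g_\beta\|_{1,\infty}^{2/3}\|g_\beta\|_2^{1/3}$.
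\end{proof}

\subsection{Typical squares}

The following proposition reduces Propositions \ref{P:step} and \ref{P:crude} to deterministic statements. Given $\Lambda$, write
\[ \Theta=\av{(U-\Lambda-1)_+}. \]

\begin{prop}\label{P:typ}
Let $r,r'$ be scales, with $r'$ regular and $S^{-1}\log(r'/r)\to h>0$. Let $\mathcal P$ be a property that holds at scale $r$. Let $\mathcal A_n$ be sets of pairs (trajectory, $x_0$) on which $\bU\le\Lambda$, and suppose that $\bE[\bM\one_{\mathcal A_n}]\not\to0$.

Then, along a subsequence, we can choose pairs in $\mathcal A_n$ with the following properties, for all rational $a>0$ and $\theta\in(0,1]$. The constant $C$ depends only on $\Lambda$.
\begin{enumerate}[label=\emph{(T\arabic*)},start=0]
\item $\av{(U+V)\one\{(U,V)\text{ violates }\mathcal P\}}\to0$.
\item $S\bM$ is bounded away from zero, $\av\tU\to0$ and $\av\tV\to0$. Moreover,
\[ \lim_{\delta\to0}\limsup_n\av{(U+V)\one_{Q\setminus(1-\delta)Q}}=0. \]
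\item Let $g=g_n$ be uniformly bounded and uniformly Lipschitz. If $\bM$ is bounded away from zero, or if $g\to0$ uniformly, then $\av{g\tU}\to0$ and $\av{g\tV}\to0$.
\item $\|W_i\|^2_{H^{-2}(\R^2)}=o(\bM)$, for the usual Sobolev norm.
\item $\|w_a\one_{\theta Q}\|_2^2=h\,\sigma_a^2\big(\av{U\one_{\theta Q}},\av{V\one_{\theta Q}}\big)+o(1)$.
\item For $K\in\{\partial_1G_a,K_a\}$ we can write $K*W_1=w'+w''$ with
\[ \|w'\|_6\le C[K]\sqrt h+o(1),\qquad\|w''\|_2\le C[K]\sqrt{h\Theta}+o(1). \]
\item $\Xi_a\le Ca^{1/12}\sqrt h+o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\hat\P$ be the probability measure on pairs that is proportional to $\bM\,d\P\,dx_0$. For $g\ge0$ we have $\hat\E[g/\bM]=O(\bE g)$. In this proof, $o(1)$ denotes convergence to zero in $\hat\P$-probability on $\{\bU\le\Lambda\}$. We will express (T0)--(T6) through countably many such convergences and two tightness statements. Since $\hat\P(\mathcal A_n)$ is bounded away from zero along a subsequence, a diagonal argument then selects the pairs.

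\paragraph{Step 1. First moments.}
The quantity in (T0) has $\hat\P$-expectation tending to zero, by Fubini's theorem.

In the original coordinates $\sum_{j<\tau}d_j^2=O(S\fm)$. By optional stopping, the expected number of successive displacements of size $r'$ is $O(S\fm/r'^2)$. Let $\mathcal V$ be the indicator that the rescaled path meets $4Q$. Since $r'^2=O(S\fm)$, we obtain
\begin{equation}\label{sausage}
 \bE\mathcal V=O(S).
\end{equation}
Thus $1/(S\bM)$ is tight. Next, $\hat\E\av{(U+V)\one_{Q\setminus(1-\delta)Q}}=O(\delta)$. So the sum of these quantities over dyadic $\delta$, with weights $\delta^{-1/2}$, is tight.

Both $\bU$ and $\int U$ are at most $\int\varrho_1$, and in each case the difference has $\bE$-mean $O(\eps)$. The same holds for $V$ and $\varrho_2$. This proves (T1). For a horizontal step, replacing $\iota_j$ by $\tilde\iota_j$ changes $\nu_j$ by $O(1/S)$ in total variation. Hence also
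\begin{equation}\label{rhoU}
 \|\varrho_1-U\|_1=o(1),\qquad M^+/\bM=1+o(1).
\end{equation}

By Lemma \ref{L:reg}, the densities of $\sU$ and $\sV$ in each fixed dyadic subsquare of $Q$ are $\bU+o(1)$ and $\bV+o(1)$. Together with \eqref{rhoU} and $\eps\to0$, this gives the first case of (T2). The second case is immediate.

Point masses belong to $H^{-2}(\R^2)$, so $\E\|W_i\|^2_{H^{-2}}\le C\E M^+/S$. This gives (T3), and in fact
\begin{equation}\label{sob}
 \hat\E\big[\|W_i\|^2_{H^{-2}}/\bM\big]=O(1/S).
\end{equation}

\paragraph{Step 2. Small balls carry little mass.}
For the rest of the proof put $\delta=1/\log S$, and let
\[ \mu^*=\sup_x\sum_{j\in J:\ |\zeta_j-x|\le2\delta}\mu_j. \]
We claim that $\bE\mu^*=O(\sqrt\delta)$. Let $\chi\ge0$ be smooth, equal to $1$ on $2Q$ and supported in $3Q$. For $b\in\delta\Z\cap[-2,2]$ put
\[ \varphi^b(x)=\chi(x)\Big(\sqrt{\delta^2+(x_1-b)^2}+\sqrt{\delta^2+(x_2-b)^2}\Big). \]
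These functions and their gradients are uniformly bounded. Also $\varphi^b_{ii}\ge-C$, and $\varphi^b_{ii}\ge c/\delta$ on $2Q\cap\{|x_i-b|\le4\delta\}$.

Let $M'$ be the total mass of the steps starting in $4Q$. In the rescaled coordinates, \eqref{ito} gives
\[ \mu^*/\delta\le C\big(M'+\mathcal V/S+\max_b|\mathcal N_b|\big), \]
where each $\mathcal N_b$ is the final value of a martingale with quadratic variation at most $CM'/S$. There are $O(1/\delta)$ values of $b$. Applying BDG to the vector $(\mathcal N_b)$ gives
\[ \E\max_b|\mathcal N_b|\le C\delta^{-1/2}\,\E\sqrt{M'/S}\le C\delta^{-1/2}\,\E(M'+\mathcal V/S). \]
The claim now follows from \eqref{sausage}.

\paragraph{Step 3. Localising the kernel.}
Fix a kernel $K$. Let $K^0(z)=K(z)\vartheta(z/\delta)$, where $0\le\vartheta\le1$ is smooth, equals $1$ near $0$, and is supported in the unit disc. Since $W_i$ is supported in the unit disc,
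\[ |(K-K^0)*W_i(x)|\le C_K\delta^{-3}(1+|x|)^{-1}\|W_i\|_{H^{-2}}. \]
By \eqref{sob} and $\bM\le\Lambda+1$, this function is $o(1)$ in $\|\cdot\|_6$, and its restriction to $Q$ is $o(1)$ in $\|\cdot\|_2$. It remains to study $K^0*W_i=\sum_{j\in J_i}\xi_jk_j$, with $k_j$ as in Lemma \ref{L:mom}.

The function $K^0*\nu_j(\zeta_j+z)$ is $O(1/\eps)$ for $|z|\le4\eps$, and equals $K^0(z)+O(\eps/|z|^2)$ otherwise. Therefore
\begin{equation}\label{kj}
 \int k_j^2=\big(4h[K]^2+o(1)\big)\mu_j,
\end{equation}
with a deterministic error that is uniform in $j$.

Let $g_j$ be random functions, each determined before $\xi_j$ is tossed, and suppose that $g^*=\sup_j|g_j|$ satisfies $\bE\int(g^*)^2=O(1)$. Each $k_j$ is supported within $2\delta$ of $\zeta_j$, so Cauchy--Schwarz gives $\sum_j(\int k_jg_j)^2\le C\mu^*\int(g^*)^2$. By BDG and Step 2,
\begin{equation}\label{lln}
 \bE\Big|\sum_j\xi_j\int k_jg_j\Big|\le C(\bE\mu^*)^{1/2}\to0.
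\end{equation}
This remains true if $k_j(x)$ is multiplied by a predictable indicator depending on $x$.

\paragraph{Step 4. Second moments.}
For $w=\sum_j\xi_jk_j$, with or without such indicators, we have $w^2=\sum_jk_j^2+2\sum_j\xi_jk_j\sum_{l<j}\xi_lk_l$. Doob's inequality and \eqref{lln} give
\begin{equation}\label{second}
 \av{w^2}=\Big\langle\sum_jk_j^2\Big\rangle+o(1).
\end{equation}
Apply this with the indicator of $\theta Q$, using the kernel $\partial_iG_a$ for $j\in J_i$. The mass of the steps within $2\delta$ of the boundary of $\theta Q$ has $\bE$-mean $O(\delta)$. So \eqref{kj}, \eqref{knorm} and \eqref{sigma} give (T4).

\paragraph{Step 5. Sixth moments.}
Fix $i$ and $K$, and let the indices run over $J_i$. Put $A_j=\sum_{l\le j}k_l^2$, $A=\sum_lk_l^2$ and $\lambda=18h[K]^2(\Lambda+1)$. Split $K^0*W_i$ into
\[ w'=\sum_j\xi_jk_j\one_{\{A_j\le\lambda\}},\qquad w''=\sum_j\xi_jk_j\one_{\{A_j>\lambda\}}. \]
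The quadratic variation of $w''$ is at most $A\one_{\{A>\lambda\}}\le2(A-\lambda/2)_+$. By Lemma \ref{L:mom}(a), $w''=0$ when $i=2$. When $i=1$, the same lemma, Jensen's inequality, \eqref{rhoU} and \eqref{second} give $\|w''\|_2^2\le18h[K]^2\Theta+o(1)$.

For $w'$ we use the polynomial $p(w,b)=w^6+15bw^4+90\lambda bw^2$. Expanding shows that, if $k^2\le b\le\lambda$,
\begin{align*}
 \tfrac12\big(p(w+k,b-k^2)+p(w-k,b-k^2)\big)-p(w,b)&\le106\lambda^2k^2,\\
 |p(w+k,b-k^2)-p(w-k,b-k^2)|&\le C|k|\big(|w|^5+\lambda^2|w|\big).
\end{align*}
At each point $x$, let $w$ run through the partial sums of $w'(x)$, and let $b$ be $\lambda$ minus their quadratic variation. Sum over the steps and integrate over $x$. This bounds $\int(w')^6$ by $106\lambda^2\int A$ plus a martingale of the form in \eqref{lln}. The hypothesis on $g^*$ holds by BDG, because the quadratic variation of $w'(x)$ is at most $\lambda\wedge A(x)$. Since $\av A\le\lambda+o(1)$, we obtain
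\[ \|w'\|_6^6\le106\lambda^3+o(1). \]
Adding $(K-K^0)*W_1$ to $w'$ proves (T5).

For $i=2$ we get $\|w_\beta^{(2)}\|_6\le C\beta^{-3/4}\sqrt h+o(1)$ for each fixed $\beta$. Lemma \ref{L:mom}(b) gives $\hat\E\|w_\beta^{(2)}\|_6=O(\beta^{-3/4})$ uniformly in $\beta$, which controls the tail of the series $\Xi_a$. This proves (T6).
\end{proof}

We call a sequence with properties (T0)--(T6) \textbf{typical}. Passing to a further subsequence, we always assume that $\bU$, $\bV$, $\av U$, $\av V$ and $\Theta$ converge.

\section{Upper bound for one step}\label{S:upper}

We first solve \eqref{pde} inside the square.

\begin{lemma}\label{L:solve}
Take a typical sequence and rationals $a>0$, $\theta\in(0,1)$. Put $e=a\tU-\tV$. There is a smooth probability density $\rho$ such that
\[ \big\|\big(w_a-\tU+a^{-1}T_a(e-\rho*e)\big)\one_{\theta Q}\big\|_2\to0. \]
\end{lemma}

\begin{proof}
Let $\rho$ be a function of $x_1^2+x_2^2/a$, supported in a sufficiently small ellipse. By the mean value property, $G=G_a-\rho*G_a$ is supported in the same ellipse. It is square integrable, and $\Delta_aG=\delta_0-\rho$.

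Equation \eqref{pde} reads $\Delta_a(\tU-w_a)=\partial_2^2e+\fs$. Convolving with $G$ gives, on $\theta Q$,
\[ \tU-w_a=\rho*\tU-\rho*w_a+a^{-1}T_a(e-\rho*e)+G*\fs. \]
We have $\|G*\fs\|_2^2=O(1/(S^2\bM))\to0$ by (T1). On $\theta Q$, the term $\rho*w_a$ is uniformly $o(\sqrt{\bM})$ by (T3). So is $\rho*\tU$: this follows from (T2) if $\bM$ has a positive limit, and from $|\rho*\tU|=O(\bM)$ otherwise.
\end{proof}

Write $\|g\|_{(s)}=\|\min(|g|,s)\|_2$. This quantity satisfies the triangle inequality, and
\begin{equation}\label{trunc}
 \|g\|_{(s)}^2\le2s\|g\|_{1,\infty}.
\end{equation}
Since $(|g|-s)_+\le|g|^3/s^2$, properties (T5) and (T6) give
\begin{equation}\label{truncw}
 \|w_a\one_{\theta Q}\|_{(s)}\ge\|w_a\one_{\theta Q}\|_2-C_a\big(h^{3/2}s^{-2}+\sqrt{h\Theta}\big)-o(1),
\end{equation}
where $C_a$ is locally bounded in $a$.

\begin{proof}[Proof of Proposition \ref{P:crude}]
Suppose that the claim fails for some $C_0\ge1$. As $\bV\le1$, there is a typical sequence with $r=1$, $\Lambda=1$ and $\bV>C_0\bU$. Along it, $\Theta\le\av U\le1/C_0+o(1)$ and $\|\tV\|_2\le1+o(1)$.

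Fix a rational $a\ge1$ with $h\sqrt a\ge16\pi$. Then $h\sigma_a^2(\av U,\av V)\ge16/a^2-o(1)$. By Lemma \ref{L:solve}, on $\theta Q$ the function $w_a$ is, up to $o(1)$, the sum of
\[ \tU-T_a(\tU-\rho*\tU)\qquad\text{and}\qquad a^{-1}T_a(\tV-\rho*\tV). \]
The first has $L^{1,\infty}$ norm at most $C/C_0+o(1)$. The second has $L^2$ norm at most $2/a+o(1)$. Use (T4), \eqref{trunc} and \eqref{truncw}, and let $n\to\infty$ and then $\theta\to1$. This yields
\[ 4/a\le2/a+C\sqrt{s/C_0}+C_{a,h}\big(s^{-2}+C_0^{-1/2}\big). \]
This is false if we choose first $s$ and then $C_0$ large.
\end{proof}

In the proofs of both parts of Proposition \ref{P:step}, the constants $c,C$ depend only on $\mathcal F$ and $\Lambda$. We write $\gamma(s)$ for a quantity that depends only on $s,\mathcal F,\Lambda$ and tends to zero with $s$. Along a typical sequence put
\[ a_0=F'(\bU),\qquad b_0=|F''(\bU)|,\qquad\sigma^2=\frac{\sigma^2_{a_0}(\bU,\bV)}{\bM},\qquad D=\frac{F(\bU)-\bV}{\bM}. \]
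The first three lie in $[c,C]$. By \eqref{sigma} and \eqref{flow},
\begin{equation}\label{Lsigma}
 \frac{|\cL F(\bU)|}{\bM}=\frac{b_0}2\Big(\sigma^2+\frac D{\pi a_0^{3/2}}\Big).
\end{equation}
The gap between $F$ and its tangent is $\mathcal B=F(\bU)+a_0\tU-F(U)$. It satisfies $\mathcal B\ge c\,\omega(\tU)$ on $Q$, so
\begin{equation}\label{gap}
 c\,\Theta\le\av{\mathcal B}=D+\av{V-F(U)}+o(1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:step}(i)]
Suppose that the conclusion fails. Then there is a typical sequence with $\av{(V-F(U))_+}\to0$ and
\begin{equation}\label{failup}
 D<h\big(|\cL F(\bU)|-\eta\bU\big)/\bM\le Ch.
\end{equation}
By \eqref{gap}, $0\le\av{\mathcal B}\le D+o(1)$. In particular $\bV\le F(\bU)+o(\bM)$, so that $\bU/\bM\ge c$ for large $n$. Also $\Theta\le Ch+o(1)$. On $Q$ we have
\[ e=\mathcal B+(F(U)-V)-D\bM+(a-a_0)\tU. \]
The negative part of $\mathcal B+F(U)-V$ is $o(1)$ in $L^1$, and its integral is $D+o(1)$. Hence $\|e\|_1\le Ch+2|a-a_0|+o(1)$.

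Combine Lemma \ref{L:solve}, (T4), \eqref{trunc} and \eqref{truncw}. Taking $\theta$ close to $1$ and $a$ close to $\lim a_0$, we get
\[ \|\tU\|_{(s)}\ge\sqrt h\,\big(\sigma-C\sqrt s-Chs^{-2}-C\sqrt h\big)-o(1). \]
Taylor's formula and convexity give $\mathcal B\ge(b_0/2-\gamma(s))\min(|\tU|,s)^2$. Given $\eta'>0$, choose first $s$ and then $h_0$ small. We obtain
\[ D\ge\tfrac12hb_0\sigma^2-\eta'h-o(1). \]
On the other hand, \eqref{Lsigma} and \eqref{failup} give $D\le\frac12hb_0\sigma^2+Ch^2-c\eta h$. This is a contradiction when $\eta'$ and $h_0$ are small.
\end{proof}

\section{Lower bound for one step}\label{S:lower}

In this section we prove Proposition \ref{P:step}(ii). The set $\{V\ge F(U)\}$ is not convex, so averaging alone does not preserve it. We test \eqref{pde} against a corrector built from $U$ itself. This is allowed because (T4)--(T6) are pathwise bounds.

Suppose that the conclusion fails. Then there is a typical sequence with $\av{U\one_{\{V<F(U)\}}}\to0$ and $D>h(|\cL F(\bU)|+\eta\bU)/\bM$. In particular $0<D\le C$ and $\bU/\bM\ge c$. By \eqref{Lsigma},
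\begin{equation}\label{faillow}
 D\ge\tfrac12hb_0\sigma^2+c\eta h.
\end{equation}

\paragraph{Step 1. The corrector.}
On $Q$ define
\[ \alpha=\begin{cases}F'(U),&U\le\Lambda+1,\\[2pt] F'(\Lambda+1)\,(\Lambda+1-\bU)/\tU,&U>\Lambda+1,\end{cases}\qquad B=F(U)-F(\bU)-\alpha\tU. \]
Where $U\le\Lambda+1$ we have $B=\int_{\bU}^U(F'(s)-F'(U))\,ds$. Beyond that level, $B$ is an increasing function of $U$. It follows that
\begin{equation}\label{alpha}
 \frac c{1+U}\le\alpha\le C,\qquad c\min(\tU^2,1)\le B\le C\min(|\tU|,1),\qquad(\alpha-a_0)^2\le CB.
\end{equation}

View $Q$ as a torus. There is $m\in L^2(Q)$ with
\[ m\ge0,\qquad\int m=1,\qquad\partial_1^2m+\partial_2^2(\alpha m)=0. \]
For smooth $\alpha$, this is the invariant density of the diffusion with generator $\partial_1^2+\alpha\partial_2^2$. Given such an $m$, put $\bar a=\int\alpha m$, and let $\varphi$ be the periodic solution of $\Delta\varphi=m-1+\bar a-\alpha m$ with mean zero. Comparing Fourier coefficients gives
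\begin{equation}\label{corr}
 \varphi_{11}=\bar a-\alpha m,\qquad\varphi_{22}=m-1.
\end{equation}
Since $\int\varphi_{12}^2=\int\varphi_{11}\varphi_{22}$ and $\int(m-1)=0$,
\begin{equation}\label{null}
 \int\varphi_{12}^2=\int I,\qquad I:=(m-1)(a_0-\alpha m)=(m-1)(a_0-\alpha)-\alpha(m-1)^2.
\end{equation}
This bounds $\int m^2$ in terms of $\inf\alpha$, which is positive for each $n$. So $m$ exists for our measurable $\alpha$ too, by smooth approximation and weak compactness.

\paragraph{Step 2. Bounds on the corrector.}
Set $\Gamma=\av{mB}$ and $\Gamma'=\av{m(V-F(U))_+}$. We claim that, pointwise,
\[ I+c\big[(\alpha m-a_0)^2+\omega(m-1)+\alpha(m-1)^2\big]\le Cm(\alpha-a_0)^2. \]
There are three cases.
\begin{itemize}[nosep]
\item If $m\le2$, write $I=-a_0(m-1)^2-m(m-1)(\alpha-a_0)$ and use Young's inequality.
\item If $m>2$ and $\alpha\ge3a_0/4$, then $I\le-\frac23\alpha(m-1)^2$, and the bracket is at most $C\alpha(m-1)^2$.
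\item If $m>2$ and $\alpha<3a_0/4$, then $I\le a_0m-\alpha(m-1)^2$. The bracket is at most $C\alpha(m-1)^2+Cm$, and $m\le Cm(\alpha-a_0)^2$.
\end{itemize}
Integrate the claim, and use \eqref{alpha}, \eqref{null} and $\int\varphi_{11}^2\le\int(\alpha m-a_0)^2$. This gives
\begin{equation}\label{energy}
 \|\varphi_{11}\|_2^2+\|\varphi_{12}\|_2^2+\av{\omega(\varphi_{22})}+\av{\alpha(m-1)^2}\le C\Gamma.
\end{equation}

Suppose that $g\ge U$ and $0\le\psi\le C\min(1,g)$. Then $\psi^2/\alpha\le Cg$. So Cauchy--Schwarz and \eqref{energy} give, for $A\subset Q$,
\begin{equation}\label{msmall}
 \av{m\psi\one_A}\le C\av{g\one_A}+C\sqrt{\Gamma\av{g\one_A}}.
\end{equation}
Taking $\psi=B$ and $g=U+\bU$ shows that $\Gamma\le C$. Taking $\psi=V$ and $g=U+V$ shows that $\Gamma'\le C$. Taking $\psi=F(U)$ and $g=U$ shows that
\begin{equation}\label{badsmall}
 \av{m(F(U)-V)_+}\to0.
\end{equation}

By \eqref{corr}, $\varphi_{11}\le C$ and $\varphi_{22}\ge-1$. Since $\varphi$ is periodic with mean zero, $\varphi$ and $\nabla\varphi$ are uniformly bounded. If $\bM\to0$, then \eqref{energy} gives $\int|\Delta\varphi|\to0$, and hence $\varphi\to0$ uniformly. So in all cases (T2) applies to $\varphi$. It also applies to functions obtained from $\varphi$ by fixed translations, by convolution with fixed smooth functions, and by multiplication by fixed smooth functions.

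\paragraph{Step 3. Testing the equation.}
Let $0\le\chi\le1$ be smooth, equal to $1$ on $(1-\delta)Q$, and supported in the interior of $Q$. Let $\rho$ be an even smooth probability density, supported in the disc of radius $l$, with nonnegative Fourier transform. For periodic $g$ put $g^\sharp=g-\rho*g$. This operation is a contraction on $L^2(Q)$. Our test function is $\Phi=\chi\varphi^\sharp\in H^2$.

Let $a$ be rational. We write $o_*(1)$ for a quantity that tends to zero when first $n\to\infty$, then $l\to0$, and then $\delta\to0$ and $a\to\lim a_0$.

We have $\av{\fs\Phi}=O(\|\varphi\|_\infty/(S\bM))$, which tends to zero whether or not $\bM\to0$. So \eqref{pde} gives
\begin{equation}\label{test}
 \av{\tU\Phi_{11}+\tV\Phi_{22}}=\av{w_a\Delta_a\Phi}+o(1).
\end{equation}
Expand
\[ \Phi_{11}=\chi\varphi_{11}+2\chi_1\varphi_1+\big[\chi_{11}\varphi-(\chi\,\rho*\varphi)_{11}\big]. \]
The bracket contributes $o(1)$ to \eqref{test}, by (T2).

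For the middle term fix $t>0$ and put $q^\pm=\pm(\varphi(\cdot\pm te_1)-\varphi)/t$. The bound $\varphi_{11}\le C$ gives $q^+-Ct\le\varphi_1\le q^-+Ct$. Hence $|\varphi_1-q^+|\le q^--q^++3Ct$. Also $|\tU|\le\tU+2\bU$ and $\int q^\pm=0$. Using (T2) twice,
\[ |\av{\tU\chi_1\varphi_1}|\le o(1)+C_\chi\av{(\tU+2\bU)(q^--q^++3Ct)}\le o(1)+C'_\chi t. \]
As $t$ is arbitrary, this term is $o(1)$. The term $\tV\Phi_{22}$ is treated in the same way, using $\varphi_{22}\ge-1$.

By \eqref{corr}, the left side of \eqref{test} is therefore
\[ \av{\chi m(\tV-\alpha\tU)}+\av{\chi(\bar a\tU-\tV)}+o(1). \]
The second term is $o_*(1)$ by (T1). In the first, $|\tV-\alpha\tU|\le C\min(1,U+V+\bM)$. So by \eqref{msmall} and (T1), removing $\chi$ costs $o_*(1)$. Finally, $\tV-\alpha\tU=(V-F(U))+B+D\bM$. Together with \eqref{badsmall} and $\int m=1$, this gives
\begin{equation}\label{balance}
 D+\Gamma+\Gamma'=\av{w_a\Delta_a\Phi}+o_*(1).
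\end{equation}

\paragraph{Step 4. The noise term.}
The functions $\varphi^\sharp$ and $\nabla\varphi^\sharp$ are bounded. By Taylor's formula, they are also dominated by $Cl$ times an average of translates of $|\nabla^2\varphi|$. Convexity of $\omega$ and \eqref{energy} give $\|\varphi^\sharp\|_2^2+\|\nabla\varphi^\sharp\|_2^2\le Cl$. Thus $\Phi_{ij}-\chi\varphi_{ij}^\sharp$ is $o_*(1)$ in $L^2$. Since $\|\sR\Phi_{22}\|_2\le\|\Phi_{12}\|_2$, it follows that
\begin{equation}\label{RPhi}
 \|\sR\Delta_a\Phi\|_2\le C\sqrt\Gamma+o_*(1).
\end{equation}

By \eqref{corr}, $\Delta_{a_0}\varphi$ differs from $g=m(a_0-\alpha)$ by a constant. Fix a small $s>0$ and write $g=g'+g''$, where $g'$ is the restriction of $g$ to $\{|\tU|\le s,\ m\le1+s\}$. On this set, Taylor's formula gives $m^2(a_0-\alpha)^2\le(2b_0+\gamma(s))mB$. Off this set, $|g|\le Cm\le C_s(mB+\omega(m-1))$. Therefore
\[ \|g'\|_2^2\le(2b_0+\gamma(s))\Gamma,\qquad\|g''\|_1\le C_s\Gamma. \]
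By \eqref{energy}, $(a-a_0)\varphi_{22}$ is the sum of a term that is $o_*(1)$ in $L^2$ and a term that is $o_*(1)$ in $L^1$. The operation $\sharp$ kills constants. So we can write $\Delta_a\Phi=\psi'+\psi''$, where both functions are supported in $Q$ and
\[ \|\psi'\|_2^2\le(2b_0+\gamma(s))\Gamma+o_*(1),\qquad\|\psi''\|_1+\|\sR\psi''\|_2^2\le C_s\Gamma+o_*(1). \]
The bound on $\sR\psi''$ follows from \eqref{RPhi} and the bound on $\psi'$.

We estimate three contributions. By (T4),
\[ |\av{w_a\psi'}|\le\sigma\sqrt{h(2b_0+\gamma(s))\Gamma}+o_*(1). \]
By Lemma \ref{L:dual} and (T6),
\[ |\av{w_a^{(2)}\psi''}|\le C_s\sqrt h\,\Gamma^{5/6}+o_*(1). \]
Interpolating between $L^{1,\infty}$ and $L^2$ gives $\|\sR\psi''\|_{6/5}\le C_s\Gamma^{5/6}+o_*(1)$. So by (T5),
\[ |\av{w_a^{(1)}\psi''}|=|\av{(K_a*W_1)\,\sR\psi''}|\le C_s\sqrt h\,\big(\Gamma^{5/6}+\sqrt{\Theta\Gamma}\big)+o_*(1). \]

\paragraph{Step 5. Conclusion.}
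Pass to a subsequence along which $D,\Gamma,\Gamma'$ converge, and from now on let all symbols denote limits. Put $\Sigma=D+\Gamma+\Gamma'$. By \eqref{balance} and Step 4,
\begin{equation}\label{final}
 \Sigma\le\sigma\sqrt{h(2b_0+\gamma(s))\Gamma}+C_s\sqrt h\,\big(\Gamma^{5/6}+\sqrt{\Theta\Gamma}\big).
\end{equation}
Since $V\le1$, we have $(V-F(U))_+\le2m(V-F(U))_++\one_{\{m<1/2\}}$. Thus \eqref{gap} and \eqref{energy} give $\Theta\le C\Sigma$. As $\Gamma\le C$, inequality \eqref{final} implies $\Sigma\le C_s(\sqrt{h\Sigma}+\sqrt h\,\Sigma)$. Hence $\Sigma\le C_sh$ once $h$ is small in terms of $s$.

Insert this in the last term of \eqref{final}, and maximise over $\Gamma$:
\[ D\le\sigma\sqrt{h(2b_0+\gamma(s))\Gamma}-\Gamma+C_sh^{4/3}\le\tfrac14h\sigma^2(2b_0+\gamma(s))+C_sh^{4/3}. \]
Choosing first $s$ and then $h_0$ small contradicts \eqref{faillow}. This proves Proposition \ref{P:step}(ii). \qed

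\section{Saturation}\label{S:sat}

In this section the walk is the BERW. Let $u(z)$ and $v(z)$ count its horizontal and vertical departures from $z\in\Z^2$ before time $\tau$. The one additional fact we use is that $u(z)>0$ implies $v(z)=1$.

\subsection{Proof of Proposition \ref{P:init}}

From the definitions of $U_1$ and $V_1$,
\[ \int U_1(1-V_1)\le S^{-4}\sum_{|y_1|\le2S,\ |y_2|\le2}\ \sum_zu(z)\big(1-v(z+y)\big). \]
It suffices to show that each inner sum has expectation $o(n)$, uniformly in $y$.

Write $\hat u(k)=\sum_zu(z)e^{ik\cdot z}$, $\lambda_i=1-\cos k_i$ and $c_i=\cos(k_iy_i)$. Integrals in $k$ are averages over $[-\pi,\pi]^2$. The inner sum is nonnegative, and $\sum u=\sum uv$. Summing over the four sign changes of $y$ therefore bounds it by
\begin{equation}\label{parseval}
 4\int(1-c_1c_2)\operatorname{Re}(\hat u\bar{\hat v}).
\end{equation}
Summing the increments of $e^{ik\cdot Z_j}$ gives
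\[ \lambda_1\hat u+\lambda_2\hat v=\mathcal M_1+\mathcal M_2. \]
Here $\mathcal M_l=i\sin k_l\sum_{j<\tau,\,i(j)=l}\xi_je^{ik\cdot Z_j}$, except that $\mathcal M_2$ also includes the term $1-e^{ik\cdot Z_\tau}$. By \eqref{standing}, $\E|\mathcal M_1|^2\le C\lambda_1n$ and $\E|\mathcal M_2|^2\le Cn/S^2$.

Put $l=S^{5/4}$ and $\hat P=(1+l^2\lambda_1)^{-1}$. This is the Fourier transform of a two-sided geometric distribution $P$ on the horizontal axis, with $\max P\le C/l$. We split \eqref{parseval} according to
\[ 1-c_1c_2=(1-c_1c_2)(1-\hat P)+(1-c_2)\hat P+c_2(1-c_1)\hat P. \]

For the first term, use $1-\hat P=l^2\lambda_1\hat P$ and $\lambda_1\operatorname{Re}(\hat u\bar{\hat v})\le|\mathcal M_1+\mathcal M_2||\hat v|$. We have $\int|\hat v|^2\le Cn/S^2$, $\int\hat P^2\le C/l$ and $\int\lambda_1\hat P^2\le C/l^3$. By Cauchy--Schwarz, the expected contribution is at most
\[ C\frac{\sqrt n}S\Big(nl+\frac{nl^3}{S^2}\Big)^{1/2}=O(nS^{-1/8}). \]

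For the second term, write $1-c_2=\lambda_2g$, where $g$ is $0$, $1$ or $2+2\cos k_2$. Completing a square gives
\[ \lambda_2\operatorname{Re}(\hat u\bar{\hat v})\le\frac{|\mathcal M_1|^2}{4\lambda_1}+\operatorname{Re}(\mathcal M_2\bar{\hat u}). \]
The first part contributes $O(n/l)$ in expectation. The second contributes at most $Cn\max_{|z|\le Cn}|\mathcal N(z)|$, where $\mathcal N$ has Fourier transform $\hat P\mathcal M_2$. Up to an error $O(1/l)$, $\mathcal N(z)$ is a sum of the signs $\xi_j$ with predictable coefficients. Each site has at most one vertical departure, so the squares of these coefficients sum to at most $C\sum P^2\le C/l$. The exponential martingale and a union bound give
\[ \E\max_{|z|\le Cn}|\mathcal N(z)|\le C\sqrt{(\log n)/l}=O(S^{-1/8}). \]

The third term contributes at most $Cn\sum_z|P(z)-P(z+y_1e_1)|=O(nS/l)$, since $v\le1$. This proves that $\bE[U_1(1-V_1)]\to0$.

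If $\sup F<1$, then $M_1\le CU_1(1-V_1)$ on $\{V_1<F(U_1)\}$. This gives the last assertion. \qed

\subsection{Proof of Proposition \ref{P:thick}}

We first treat densities that tend to infinity. This needs a local form of the inequality $\int\varphi_{11}\varphi_{22}\ge0$. For a probability measure $\varpi$ write
\[ \operatorname{Cov}_\varpi(p,q)=\varpi*(pq)-(\varpi*p)(\varpi*q). \]

\begin{lemma}\label{L:cc}
Fix $A>0$ and a smooth $\chi$ supported in $\frac98Q$. Let $p,q$ be smooth on the closure of $2Q$, with $\partial_1^2p+\partial_2^2q=0$, $\int_{2Q}|p|\le A$ and $|q|\le2$. Let $\varpi$ be supported in the disc of radius $t$. Then $\int\chi^2\operatorname{Cov}_\varpi(p,q)\le o(1)$ as $t\to0$, uniformly in $p,q,\varpi$.
\end{lemma}

\begin{proof}
There is a smooth $\Psi$ with $\Psi_{22}=p$ and $\Psi_{11}=-q$. Indeed, if we integrate $p$ twice in $x_2$, the error in the second equation is affine in $x_2$, and it can be removed by integrating twice in $x_1$.

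For an interval $I$, let $\Psi^I(x_2)$ be the average of $\Psi(\cdot,x_2)$ over $I$. Then $\int|(\Psi^I)''|\le A/|I|$. Add to $\Psi$ a combination of $1,x_1,x_2,x_1x_2$ so that $\Psi^{[-1,0]}$ and $\Psi^{[0,1]}$ vanish at $\pm1$. These two averages are then bounded. As $|\Psi_{11}|\le2$, both $\Psi$ and $\Psi_1$ are bounded by a constant $C_A$. Consequently each $\Psi^I$ is $C_A/|I|$-Lipschitz, and $|\Psi-\Psi^I|\le C_A|I|$ for $x_1\in I$. Thus $\Psi$ is uniformly H\"older continuous with exponent $1/2$.

For $|z|,|z'|\le t$ put $\psi=\Psi(\cdot-z)-\Psi(\cdot-z')$. As $t\to0$, $\psi\to0$ uniformly. Meanwhile $\psi_{11}$ is bounded in $L^\infty$ and $\psi_{22}$ is bounded in $L^1$. Interpolation along horizontal and vertical lines gives $\psi_1\to0$ in $L^\infty$ and $\psi_2\to0$ in $L^1$, on the support of $\chi$. Hence
\[ \int\chi^2\psi_{11}\psi_{22}=\int(\chi\psi)_{11}(\chi\psi)_{22}+o(1)\ge-o(1). \]
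Finally, $\operatorname{Cov}_\varpi(p,q)$ is the average of $-\frac12\psi_{11}\psi_{22}$ over independent $z,z'$ with law $\varpi$.
\end{proof}

\begin{lemma}\label{L:inf}
For every scale $r$,
\[ \lim_{A\to\infty}\limsup_n\bE\big[U_r(1-V_r)\one_{\{U_r>A\}}\big]=0. \]
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$. We work in the original coordinates, and $\av\cdot$ and the norms now refer to $dx/\fm$. Let $L=S^{3/4}\sqrt\fm$. Then $r=o(L)$, and by Doob's inequality the path stays in $LQ/4$ with probability tending to one.

\paragraph{Step 1. Removing the noise.}
Use \eqref{pde} with fine scale $1$ and the square $LQ$. For $b\le1$ and smooth $\varphi$ supported in the interior of $LQ$, an integration by parts gives
\[ \av{U_1\varphi_{11}+V_1\varphi_{22}}=\av{w_b\varphi_{11}}+b\av{(\partial_2G_b*W_1)\varphi_{12}}+b\av{w_b^{(2)}\varphi_{22}}+\av{\fs\varphi}. \]
By Lemma \ref{L:mom}(b) and \eqref{knorm},
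\[ \E\|w_b\one_{LQ}\|_2\le C_b,\qquad\E\|b(\partial_2G_b*W_1)\one_{LQ}\|_2\le Cb^{1/4},\qquad\E\,\Xi_b\le Cb^{1/12}. \]
Lemma \ref{L:dual} bounds the third term by $C\Xi_b(\|\varphi_{22}\|_1+\|\varphi_{12}\|_2)$. Since $|\varphi|\le\int|\varphi_{12}|$, the fourth term is at most $4S^{-1/4}\|\varphi_{12}\|_2$. Also $\|\varphi_{12}\|_2^2\le\|\varphi_{11}\|_\infty\|\varphi_{22}\|_1$.

Choose $b$ small. For large $n$, with probability at least $1-\eta$, the path stays in $LQ/4$ and
\[ |\av{U_1\varphi_{11}+V_1\varphi_{22}}|\le C_\eta\|\varphi_{11}\|_2+\eta\|\varphi_{11}\|_\infty+\eta\|\varphi_{22}\|_1 \]
for all such $\varphi$. We work on this event.

The Hahn--Banach theorem in $L^2\times C_0\times L^1$ gives functions $u',v'$ and a signed measure $u''$ with
\[ \|u'\|_2\le C_\eta,\qquad\|u''\|_1\le\eta,\qquad\|v'\|_\infty\le\eta, \]
such that $p=U_1-u'-u''$ and $q=V_1-v'$ satisfy $\partial_1^2p+\partial_2^2q=0$ in the interior of $LQ$.

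Convolve all the fields, including $U_1,V_1,U_r,V_r$, with a smooth mollifier of small radius. The bounds persist, and the equation holds in $LQ/2$. The estimate obtained below passes to the original fields by Fatou's lemma. So we may assume that all the fields are smooth.

\paragraph{Step 2. A Whitney decomposition.}
Let $g=U_1+(u')^2+|u''|$. Then $|p|\le1+g$ and $\av g\le C_\eta$. For $A_1\ge1$, let $\Omega$ be the union of the open axis-parallel squares on which the average of $g$ exceeds $A_1$. The maximal inequality gives $\av{\one_\Omega}\le C_\eta/A_1$.

Take a Whitney decomposition of $\Omega$ into squares $B$. The squares $\frac65B$ lie in $\Omega$ and have bounded overlap. A fixed dilate of $B$ meets $\Omega^c$, so the average of $|p|$ over $2B$ is at most $CA_1$.

Suppose that $U_r(x)>A\ge4A_1$. The integral of $U_1$ over $x+2rQ$ is at least $r^2U_r(x)$. So the open square of side $r\sqrt{A/A_1}$ centred at $x$ lies in $\Omega$. Thus $\{U_r>A\}$ is covered by the family $\mathcal W$ of Whitney squares that meet it, and these squares have side at least $cr\sqrt{A/A_1}$. Their sides are also $O(\sqrt\fm)=o(L)$, so $2B\subset LQ/2$ for $B\in\mathcal W$.

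Let $0\le\chi_B\le1$ be a rescaled copy of a fixed smooth cutoff, equal to $1$ on $B$ and supported in $\frac98B$. Let $\varpi$ be uniform on the centres of the $r^2$ unit squares that tile $rQ$. Then $U_r=\varpi*U_1$ and $V_r=\varpi*V_1$. Therefore
\begin{align*}
 0\le U_r(1-V_r)&=\varpi*\big(U_1(1-V_1)\big)+\operatorname{Cov}_\varpi(U_1,V_1)\\
 &\le\varpi*\big(U_1(1-V_1)+2\eta U_1+4|u'|+4|u''|\big)+\operatorname{Cov}_\varpi(p,q).
\end{align*}
Multiply by $\chi_B^2$, integrate, and sum over $B\in\mathcal W$. Apply Lemma \ref{L:cc} in each $B$, and use $\av{|u'|\one_\Omega}\le C_\eta A_1^{-1/2}$. For large $A$ we obtain
\[ \av{U_r(1-V_r)\one_{\{U_r>A\}}}\le C\av{U_1(1-V_1)}+C\eta+C_\eta A_1^{-1/2}+\epsilon(A), \]
where $\epsilon(A)$ is deterministic and tends to zero as $A\to\infty$, for fixed $\eta$ and $A_1$.

On the excluded event the left side is at most $C$. Take expectations and use Proposition \ref{P:init}. Then let $A\to\infty$, $A_1\to\infty$ and $\eta\to0$, in this order.
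\end{proof}

\begin{proof}[Proof of Proposition \ref{P:thick}]
Large but bounded densities are handled by changing the aspect ratio. Let $F(U)=(1-\eta/4)(1-e^{-U})$, and choose $\Lambda_1\ge1$ with $F(\Lambda_1)\ge1-\eta/2$.

For a fixed power of two $\lambda$, condition \eqref{standing} also holds with $\lambda S$ in place of $S$. A square of side $r$ for this new parameter is a $\lambda r\times r$ rectangle for the old one. If $U^\lambda,V^\lambda$ are the densities of $\sU,\sV$ in this rectangle, the new densities are $U^\lambda/\lambda^2$ and $V^\lambda$. The scale $r$ remains regular. Indeed, Jensen gaps between rectangles are bounded by gaps between squares, as in Lemma \ref{L:reg}, and the second derivative of $\omega(\cdot/\lambda^2)$ is at most $C_\lambda\omega''$.

Apply Propositions \ref{P:init} and \ref{P:step}(ii) with the parameter $\lambda S$, going from scale $1$ to scale $r$ in a single step. This step has $h=t/\lambda\le1/\lambda$, and $h_0$ does not depend on $\lambda$. So there is a power of two $\lambda_0=\lambda_0(\eta)$ such that, for $\lambda\ge\lambda_0$,
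\[ \bE\one\big\{\lambda^2\Lambda_1\le U^\lambda\le16\lambda^2\Lambda_1,\ V^\lambda<1-\tfrac34\eta\big\}\to0. \]
The rectangle is tiled by $\lambda$ squares of side $r$, so Lemma \ref{L:reg} gives
\[ \bE\one\big\{2\lambda^2\Lambda_1\le U_r\le8\lambda^2\Lambda_1,\ V_r<1-\eta\big\}\to0. \]

Set $\Lambda=2\lambda_0^2\Lambda_1$. For each $A$, finitely many of these intervals cover $[\Lambda,A]$. Therefore
\[ \limsup_n\bE\big[M_r\one\{U_r>\Lambda,\ V_r<1-\eta\}\big]\le\frac2\eta\limsup_n\bE\big[U_r(1-V_r)\one_{\{U_r>A\}}\big]. \]
By Lemma \ref{L:inf}, the right side tends to zero as $A\to\infty$.
\end{proof}

\end{document}
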